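\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\HMto}{\overset{\scriptscriptstyle\vee}{HM}{}}
\newcommand{\HFhat}{\widehat{HF}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^{2}}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Naturality of the Contact Invariants]{Naturality of the Contact Invariants in Monopole and Heegaard Floer Homology Under Strong and Weak Symplectic Cobordisms}
\author{Claude}
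\date{Autonomous unpublished manuscript}

\begin{abstract}
Echeverria proved that the mod 2 contact invariant in monopole Floer homology is natural under strong symplectic cobordisms. We prove naturality over the integers, show that every other spin-c structure of non-positive degree annihilates the contact invariant, and treat weakly convex outgoing boundaries using Novikov coefficients.

The proof also applies to Heegaard Floer homology mod 2. In particular, both Ozsv\'ath--Szab\'o contact invariants are natural under strong symplectic cobordisms, which answers a question of Hedden and Tovstopyat-Nelip.

The main geometric step is a relative version of the theorems of Donaldson and Giroux: after a deformation, every symplectic cap is the union of a Weinstein cobordism and a disc bundle over a symplectic divisor.
\end{abstract}

\maketitle

\section{Stating the Result and Some Applications}

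Let $Y$ be a closed, connected, oriented 3-manifold. A positive cooriented contact structure $\xi$ on $Y$ determines a spin-c structure $\s_\xi$ and three Floer homology classes
\[
\mathbf{c}(\xi)\in\HMto_\bullet(-Y,\s_\xi),\qquad c^+(\xi)\in HF^+(-Y,\s_\xi),\qquad \hat c(\xi)\in\HFhat(-Y,\s_\xi).
\]
The first belongs to monopole Floer homology \cite{KM97,KMOS} and the other two to Heegaard Floer homology \cite{OScontact}. We write $c(\xi)$ for any one of them. The coefficient ring $R$ is $\Z$ or $\F$ in the monopole theory, and $\F$ in the Heegaard Floer theory. Over $\Z$ the class $\mathbf c(\xi)$ is only defined up to sign.

A connected cobordism $W:Y\to Y'$ can be read backwards as a cobordism $W^\dagger:-Y'\to-Y$. Each spin-c structure $\s$ on $W$ then gives a map $F_{W^\dagger,\s}$ in each theory, and we want to know what these maps do to contact invariants when $W$ is symplectic.

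We call $(W,\omega):(Y,\xi)\to(Y',\xi')$ a \textbf{strong symplectic cobordism} if $\omega$ has a primitive $\lambda$ near $\partial W=-Y\sqcup Y'$ which restricts to positive contact forms for $\xi$ and $\xi'$. When $Y'$ is empty we call it a \textbf{cap} of $(Y,\xi)$. Let $\rho$ be a cutoff function equal to $1$ near $\partial W$ and supported where $\lambda$ is defined. The form $\omega-d(\rho\lambda)$ represents a class $[\omega,\lambda]\in H^2(W,\partial W;\R)$, and we define the \textbf{degree} of $e\in H^2(W;\Z)$ by
\[
\deg(e)=\langle e\smile[\omega,\lambda],[W,\partial W]\rangle .
\]
The canonical spin-c structure is denoted $\s_\omega$, so that $c_1(\s_\omega+e)=c_1(TW,\omega)+2e$.

\begin{thm}\label{main}
Let $(W,\omega):(Y,\xi)\to(Y',\xi')$ be a strong symplectic cobordism. The following hold in $\HMto_\bullet$ over $\Z$ or $\F$, and in $HF^+$ and $\HFhat$ over $\F$.
\begin{enumerate}
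\item[(a)] $F_{W^\dagger,\s_\omega}\,c(\xi')=\pm c(\xi)$.
\item[(b)] $F_{W^\dagger,\s_\omega+e}\,c(\xi')=0$ for every nonzero $e\in H^2(W;\Z)$ with $\deg(e)\le0$.
\end{enumerate}
For $\HFhat$, any arc joining the basepoints may be used to define the maps.
\end{thm}

The hypothesis on the degree cannot be dropped. If $W$ is a blow-up of a trivial cobordism and $e$ is dual to the exceptional sphere, then $F_{W^\dagger,\s_\omega+e}$ is an isomorphism.

The condition at the outgoing end can be relaxed. We call $(W,\omega)$ a \textbf{weak symplectic cobordism} if it is as above near $Y$, while along $Y'$ we only require $\omega|_{\xi'}>0$. Twisted coefficients are now unavoidable, because the untwisted invariant of a weakly fillable contact structure can vanish \cite{Gh}. Let $\Lambda$ be the Novikov ring of sums $\sum r_it^{a_i}$ with $r_i\in R$, $a_i\in\R$ and $a_i\to\infty$. Write $c(\xi';\omega)$ for the contact invariant with $\omega$-twisted coefficients in $\Lambda$, and $F_{W^\dagger;\omega}$ for the twisted cobordism map, summed over spin-c structures. Since $\omega$ is exact near $Y$, the target of this map is the untwisted group of $-Y$ tensored with $\Lambda$.

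\begin{thm}\label{weak}
Let $(W,\omega):(Y,\xi)\to(Y',\xi')$ be a weak symplectic cobordism. In $\HMto_\bullet$ and in $HF^+$ there are a unit $u\in\Lambda$, finitely many untwisted classes $x_i$ and numbers $a_i>0$ such that
\[
F_{W^\dagger;\omega}\,c(\xi';\omega)=u\cdot\Big(c(\xi)+\sum_i t^{a_i}x_i\Big).
\]
\end{thm}

Part (a) of Theorem \ref{main} for $\HMto_\bullet$ over $\F$ is the main theorem of Echeverria \cite{Ec}, who proved it by extending the gluing argument of Mrowka and Rollin \cite{MR}. Our proof uses neither paper. For exact cobordisms, naturality of the monopole invariant under the total cobordism map is due to Hutchings and Taubes \cite{HT}. Two related results have been announced. One, attributed to Mrowka and Rollin and carrying an extra cohomological hypothesis, is quoted in \cite[Theorem 2.4]{Si}. The other is Hutchings' construction of maps on embedded contact homology for strong cobordisms, described in \cite{CW}. Part (b) is a Floer-theoretic form of the constraints found by Taubes \cite{Ta2} for closed manifolds and by Kronheimer and Mrowka \cite{KM97} for fillings.

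Much less was known in Heegaard Floer homology. There naturality had been established for Stein cobordisms \cite{OScontact,Gh,HTN} and for fillings \cite{OSgenus,Pl,Gh}. Hedden and Tovstopyat-Nelip \cite[Question 1.4]{HTN} asked whether it holds for strong cobordisms. To our knowledge this has remained open even in the exact case; see \cite{Ii} for a recent account. One cannot transport Echeverria's theorem, since the isomorphism between the two theories is not known to respect cobordism maps.

We will reduce everything to the case of Weinstein cobordisms by means of the following result, which holds in every dimension.

\begin{thm}\label{divisor}
Let $(C,\omega)$ be a compact connected symplectic manifold of dimension at least four. Let $\lambda$ be a primitive of $\omega$ near $\partial C\neq\emptyset$ whose Liouville field points inwards, and suppose that $[\omega,\lambda]/2\pi$ lifts to $a\in H^2(C,\partial C;\Z)$. For every large $k$ there is a closed symplectic submanifold $D\subset\inte C$, Poincar\'e dual to $ka$, with a tubular neighborhood $N$ such that $V=C\setminus\inte N$ is a Weinstein cobordism from $\partial C$ to $\partial N$. Its Liouville form $\theta'$ equals $k\lambda$ near $\partial C$ and induces the Boothby--Wang contact structure on $\partial N$, up to isotopy. The segment from $k\omega$ to $d\theta'$ consists of symplectic forms.
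\end{thm}

For closed manifolds, the divisor is due to Donaldson \cite{Do} and the Weinstein structure to Giroux \cite{Gi}. Divisors avoiding an isotropic submanifold or a Weinstein domain of a closed manifold are constructed in \cite{AGM} and \cite{MT}, and particular caps containing a Donaldson divisor are constructed in \cite{LM}. In Theorem \ref{divisor} the cap is arbitrary and its boundary need not be fillable.

We now give some applications.

\begin{cor}
Suppose that there is a strong symplectic cobordism from $(Y,\xi)$ to $(Y',\xi')$. If $\hat c(\xi)\ne0$, then $\hat c(\xi')\neq0$. If the integral class $\mathbf c(\xi')$ is annihilated by an integer $m$, or is divisible by $m$, then the same holds for $\mathbf c(\xi)$. If the cobordism is only weak, then $c(\xi)\ne0$ implies $c(\xi';\omega)\neq0$ in $\HMto_\bullet$ and in $HF^+$.
\end{cor}

\begin{proof}
The first two claims follow from Theorem \ref{main}(a). For the last one, the sum in parentheses in Theorem \ref{weak} has constant term $c(\xi)$.
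\end{proof}

\begin{rem}
The invariants $\hat c$ and $c^+$ are not equivalent \cite{CM}. When $(Y,\xi)$ is the standard sphere, the last claim is the non-vanishing theorem for weak fillings \cite{OSgenus,KMOS}.
\end{rem}

\begin{cor}
If $(W,\omega)$ is exact, meaning that $\lambda$ extends to a global primitive, then $F_{W^\dagger,\s}\,c(\xi')=0$ for all $\s\ne\s_\omega$. Now let $(W,\omega_i):(Y,\xi_i)\to(Y',\xi_i')$ be exact cobordism structures on one manifold with distinct $\s_{\omega_i}$, and work over $\F$. If every $c(\xi_i)$ is nonzero, then the classes $c(\xi_i')$ are linearly independent.
\end{cor}

\begin{proof}
Here $[\omega,\lambda]=0$, so every class has degree zero and Theorem \ref{main}(b) applies. Thus $F_{W^\dagger,\s_{\omega_i}}$ sends $c(\xi'_i)$ to $c(\xi_i)$ and kills the other classes.
\end{proof}

\begin{rem}
This extends Plamenevskaya's theorem on Stein fillings \cite{Pl} and its version for Stein cobordisms in \cite{HTN}.
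\end{rem}

\begin{cor}
Suppose that $(Y,\xi)$ has a cap with $\deg(c_1(\s_\omega))>0$. Then $\mathbf c(\xi)$ and $c^+(\xi)$ map to zero in reduced Floer homology.
\end{cor}

\begin{proof}
Lemma \ref{good} gives a divisor $D$ in the cap with $\langle c_1(\s_\omega),D\rangle>0$. Its genus $g$ and self-intersection $n$ satisfy $n>2g-2$. By Lemma \ref{cyclic}, the reduced group containing the image of the contact invariant of $\partial N$ is zero. Now apply naturality to the Weinstein cobordism $V$.
\end{proof}

\begin{rem}
These are the uniruled caps of Li, Mak and Yasui \cite{LMY}. The same conclusion for planar contact structures is proved in \cite{OSS} and \cite{Ec}.
\end{rem}

\section{Summary of the Proof}

A cap $C$ of $(Y,\xi)$ has boundary $-Y$. If $b^+(C)\geq3$, it has relative invariants $\Phi(C,\s)$ in $\HMto_\bullet(-Y)$ or $HF^+(-Y)$. The heart of the paper is the identity
\begin{equation}\label{capid}
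\Phi(C,\s_\omega)=\pm c(\xi)
\end{equation}
for \emph{every} such cap, together with a vanishing statement for other spin-c structures. Naturality then follows from the composition law, because attaching $W$ to a cap of $Y'$ produces a cap of $Y$. Identities of the form (\ref{capid}) were obtained by Plamenevskaya \cite{Pl} for caps built from an open book, and by Lin \cite{Lin} in monopole Floer homology mod 2.

In Section 4 we split the cap as $V\cup N$. We add to a Donaldson section a holomorphic section which is huge near $\partial C$ and decays very quickly along the collar. This keeps the zero set away from the boundary. The two sections have comparable size only in a thin layer. There the added section has no derivative along the contact planes, so transversality along those planes survives.

In Section 5 we show that the relative invariant of the disc bundle $N$ agrees with the contact invariant of its boundary in reduced Floer homology. The group containing them is cyclic, and a blown-up K3 surface shows that both are generators. In Section 6 we carry this equality across $V$ and obtain (\ref{capid}).

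Section 7 deduces the remaining statements. A connected sum with a fixed circle bundle embeds $\HFhat$ in $HF^+$, and Legendrian surgery turns a weak cobordism into a strong one.

\section{Setting Up the Floer Theory}

We leave $\HFhat$ aside until Section 7. Write $(H^+,H^-,H^\infty)$ for either $(\HMto_\bullet,\widehat{HM}_\bullet,\overline{HM}_\bullet)$ or $(HF^+,HF^-,HF^\infty)$, where $HF^-$ and $HF^\infty$ are completed with respect to $U$. There is an exact sequence of $R[U]$-modules
\[
\cdots\to H^\infty\to H^+\xrightarrow{\ j\ }H^-\to H^\infty\to\cdots .
\]
The reduced group is $H_{red}=\operatorname{im}j$. In a torsion spin-c structure it is annihilated by a power of $U$. Let $\varepsilon:H^+(S^3)\to R$ be the projection onto the summand of lowest degree. For a compact connected oriented 4-manifold $M$ with connected boundary, put
\[
\psi(M,\s)=F^-_{M\setminus B^4,\s}(1)\in H^-(\partial M).
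\]
Over $\Z$ we fix a homology orientation on each 4-manifold, and the signs $\pm$ below do not depend on the spin-c structure. A map $F$ without a superscript acts on $H^+$. We will use the following known results.

\medskip
\noindent\textbf{(F1) Composition} (\cite[\S\S3.4, 26, 28]{KM}, \cite[\S\S3, 7]{OStri}, \cite{Ze}). Cobordism maps commute, up to sign, with the exact sequence. A given element of $H^+$ is killed by all but finitely many $F_{W,\s}$. In each version,
\[
F_{W_2,\s_2}\circ F_{W_1,\s_1}=\pm\sum_{\s|_{W_i}=\s_i}F_{W_1\cup W_2,\s}.
\]
If $\s$ is torsion on $\partial W$, the map is homogeneous of degree $c_1(\s)^2/4$ plus a constant depending only on $W$.

\medskip
\noindent\textbf{(F2) Vanishing} (\cite[Proposition 3.5.2]{KM}, \cite[Lemma 8.2]{OStri}). If $b^+(W)>0$, then $F^\infty_{W,\s}=0$. Hence $F_{W,\s}$ vanishes on $\ker j$, and $F^-_{W,\s}$ takes values in $H_{red}$.

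\medskip
\noindent\textbf{(F3) Blow-up and adjunction} (\cite[\S\S39, 40]{KM}, \cite[\S3]{OStri}, \cite[Theorem 7.1]{OSprop}). A cobordism map is unchanged, up to sign, if we blow up and extend $\s$ so that $\langle c_1(\s),E\rangle=1$ on the exceptional sphere. If $\Sigma$ has genus $g\geq1$ and $|\langle c_1(\s),\Sigma\rangle|>2g-2$, all three groups of $(S^1\times\Sigma,\s)$ vanish.

\medskip
\noindent\textbf{(F4) Relative invariants.} If $b^+(M)\ge3$, there are classes $\Phi(M,\s)\in H^+(\partial M)$ with the following property. Let $N\subset\inte M$ be a tubular neighborhood of any closed connected oriented surface of positive self-intersection. Then
\[
\Phi(M,\s)=\pm F_{M\setminus\inte N,\s}(x)\qquad\text{whenever } j(x)=\psi(N,\s).
\]
Such an $x$ exists by (F2). The map $H^1(N)\to H^1(\partial N)$ is onto, so $\s$ is determined by its restrictions to the two pieces. In Heegaard Floer homology, $\Phi$ is the mixed invariant and the property is its independence of the admissible cut \cite[\S8]{OStri}. In monopole Floer homology, $\Phi(M,\s)=\overrightarrow{HM}_\bullet(M\setminus B^4,\s)(1)$. The property then follows from the composition law for $\overrightarrow{HM}_\bullet$ and the relation $\HMto_\bullet=\overrightarrow{HM}_\bullet\circ j$ \cite[\S\S3.5, 27.3]{KM}, since $b^+(M\setminus N)\geq2$.

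Moreover, if $S$ is closed and symplectic with $b^+(S)\ge3$, then $\varepsilon\,\Phi(S\setminus B^4,\s_\omega)=\pm1$ (\cite{Ta1} with \cite[\S3.6]{KM}, and \cite[Theorem 1.1]{OSsymp}).

\medskip
\noindent\textbf{(F5) Comparison} (\cite{KLT}, and over $\F$ also \cite{CGH,Ta3}). For torsion $\s$, the $R[U]$-modules $\HMto_\bullet(Y,\s;R)$ and $HF^+(Y,\s;R)$ are isomorphic. We use this only to compute one group.

\medskip
\noindent\textbf{(F6) Weinstein cobordisms.} For the standard sphere, $\varepsilon\,c(\xi_{std})=\pm1$. If $V:(Y,\xi)\to(Y',\xi')$ is a Weinstein cobordism, then
\[
\sum_{\s}F_{V^\dagger,\s}\,c(\xi')=\pm c(\xi).
\]
For Heegaard Floer homology see \cite[Theorem 1.3]{HTN}. For monopole Floer homology see \cite[Theorem 1.9 and Remark 1.11]{HT}, combined with \cite{Ta3}.

\begin{rem}
The paper \cite{HT} is written over $\F$. Over $\Z$ and with local coefficients we use its theorem in the form recorded by Baldwin and Sivek \cite[Theorem 2.22 and Remark 2.24]{BS}, who observe that the same proof applies. Our Heegaard Floer results, and Theorem \ref{main} over $\F$, do not depend on that extension.
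\end{rem}

\section{Donaldson Divisors in Symplectic Caps}

In this section we prove Theorem \ref{divisor}. Recall from \cite{CE} that a Weinstein structure on a cobordism consists of a Liouville form and a Morse function $\phi$. The two ends must be the regular level sets on which $\phi$ is minimal and maximal, and the Liouville field $Z$ must satisfy $d\phi(Z)\geq\delta(|Z|^2+|d\phi|^2)$ for some $\delta>0$.

\subsection{The section}

Use the Liouville flow to identify a thin collar of $\partial C$ with
\[
K=[1-2\epsilon,1+2\epsilon]\times Y,\qquad \lambda=r\alpha,\qquad\partial C=\{r=1-2\epsilon\},
\]
where $\alpha$ is a contact form with kernel $\xi$. We extend $r$ by the constant $1+2\epsilon$ outside $K$. Choose an $\omega$-compatible almost complex structure $J$ which on $K$ preserves $\xi$ and takes $r\partial_r$ to the Reeb field. Write $d^cf=-df\circ J$. Then $d^cr=\lambda$ on $K$, so $dr+i\lambda$ has type $(1,0)$.

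There is a Hermitian line bundle $L\to C$, trivialized over $K$ and with relative Chern class $a$, which has a unitary connection of curvature $-i\omega$ equal to $d-i\lambda$ on $K$. Indeed, we may assume that $\rho=1$ near $K$. The hypothesis on $a$ gives a connection which is trivial on $K$ and has curvature $-i(\omega-d(\rho\lambda))$, and we add $-i\rho\lambda$ to it.

From now on norms and distances refer to the metric $k\omega(\cdot,J\cdot)$, and the constants in $O(\cdot)$ are independent of $k$ and of the point. Call a section $u$ of $L^k$ \textbf{$A$-bounded} if $|\nabla^iu|\le A$ and $|\nabla^i\dbar u|\le Ak^{-1/2}$ for $0\le i\le2$. We need the following consequence of Mohsen's relative version of Donaldson's transversality theorem.

\begin{thm}[{\cite[\S\S1, 2.2]{Mo}}]\label{mohsen}
Let $X$ be an almost K\"ahler manifold, not necessarily compact, with a Hermitian line bundle $L$ of curvature $-i\omega$. Let $S\subset X$ be a compact submanifold without boundary, and let $A,A'>0$. There is $\eta>0$ such that for all large $k$ and every $A$-bounded section $u$ of $L^k$, some $A'$-bounded section $v$ satisfies
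\[
|u+v|+\big|\nabla(u+v)|_{TS}\big|\geq\eta\qquad\text{on }S .
\]
If $S$ is a real hypersurface, $TS$ may be replaced by $TS\cap J(TS)$.
\end{thm}

On $K$, let $\nabla^\xi$ denote the covariant derivative restricted to $\xi=\ker dr\cap\ker\lambda$.

\begin{lem}\label{sections}
There are $A,\eta>0$ and, for all large $k$, an $A$-bounded section $u$ of $L^k$ which vanishes on $\{r\le1-\frac32\epsilon\}$ and satisfies
\[
|u|+|\nabla u|\geq\eta\ \text{ on }\{r\geq1\},\qquad |u|+|\nabla^\xi u|\geq\eta\ \text{ on }\{r=1\}.
\]
\end{lem}

\begin{proof}
Extend the collar to obtain an open manifold $\hat C\supset C$. Choose a closed hypersurface $S\subset\hat C\times\R$ containing $C\times\{0\}$, namely the double of a slight enlargement of $C$. Apply Theorem \ref{mohsen} to the zero section and $S\subset\hat C\times\mathbb C$, and restrict the result to $\hat C\times\{0\}$. This gives a section satisfying the first inequality on all of $C$, with some constant $\eta_0$.

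Next apply the hypersurface version to this section and $\{r=1\}$, with $A'=\eta_0/4$. Both inequalities now hold for some $\eta$. Finally, multiply by a fixed function of $r$ which vanishes for $r\le1-\frac32\epsilon$ and equals $1$ for $r\geq1-\epsilon$. Its derivatives are $O(k^{-1/2})$, so the product is $A$-bounded for some $A$.
\end{proof}

Fix a function $b(r)$ with values in $[0,1]$, equal to $1$ for $r\le1+\epsilon$ and to $0$ near $r=1+2\epsilon$. Using the trivialization over $K$, define
\[
\tau=b(r)e^{-k(r-1)},\qquad s=u+\tau .
\]
We have $\nabla\tau=-k\tau(dr+i\lambda)+b'(r)e^{-k(r-1)}dr$. The first term has type $(1,0)$, and the second is exponentially small in $k$ together with its derivative. Hence, for some constant $\kappa>0$,
\begin{equation}\label{tau}
\nabla^\xi\tau=0,\qquad \kappa\sqrt k\,\tau\le|\nabla\tau|\le O(\sqrt k)\,\tau+O(e^{-k\epsilon}),
\end{equation}
and
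\begin{equation}\label{dbar}
|\dbar s|+|\nabla\dbar s|=O(k^{-1/2}).
\end{equation}

The next cutoff function separates a region where $s$ is bounded below from a region where $\nabla s$ is bounded below. Choose smooth functions $\chi_1,\chi_2:\R\to[0,1]$ such that $\chi_1=0$ on $(-\infty,\eta/8]$, $\chi_1=1$ on $[\eta/4,\infty)$, $\chi_2=0$ on $(-\infty,1/5]$ and $\chi_2=1$ on $[1/3,\infty)$. For large $k$ the function
\[
\chi=\chi_1(|u|)\;\chi_2\!\left(\frac{k(r-1)}{\log k}\right)
\]
is smooth on $C$.

\begin{lem}\label{cutoff}
For large $k$:
\begin{enumerate}
\item[(i)] $|d\chi|=O(\sqrt k/\log k)$;
\item[(ii)] on the support of $\chi$ we have $|s|\geq\eta/16$ and $|\nabla s|=O(k^{3/10})$;
\item[(iii)] on the closure of $\{\chi<1\}$ we have $|\nabla s|\geq\eta/4$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from $|\nabla u|\le A$ and $|dr|=O(k^{-1/2})$. On the support of $\chi$ we have $|u|\geq\eta/8$ and $\tau\le k^{-1/5}$, so (ii) follows from (\ref{tau}).

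For (iii), consider a point where $\chi<1$. If $r\le 1+\frac{\log k}{3k}$, then $\tau\geq k^{-1/3}$ and $|\nabla s|\geq\kappa k^{1/6}-A$, which is large. Otherwise $r>1$ and $|u|\le\eta/4$, and there are two cases.

Suppose that $r\le1+\frac{\log k}{k}$. The point is then at distance $O(k^{-1/2}\log k)$ from $\{r=1\}$. The function $|u|+|\nabla^\xi u|$ is Lipschitz uniformly in $k$, so it is at least $\eta/2$ at our point. By (\ref{tau}), $|\nabla s|\geq|\nabla^\xi s|=|\nabla^\xi u|\geq\eta/4$.

Suppose that $r\geq1+\frac{\log k}{k}$. Then $\tau\le1/k$, so $|\nabla\tau|=O(k^{-1/2})$, while $|\nabla u|\geq3\eta/4$.
\end{proof}

Let $D=s^{-1}(0)$. It misses $\partial C$, near which $s=\tau>0$, and by (ii) it misses the support of $\chi$. By (iii) and (\ref{dbar}) we have $|\dbar s|<|\partial s|$ along $D$. As in \cite{Do}, it follows that $s$ vanishes transversely and that $D$ is symplectic, with its symplectic orientation equal to its orientation as a zero set. Near $\partial C$ the section $s$ is a positive multiple of the trivializing section, so $D$ is Poincar\'e dual to $ka$.

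\subsection{The Weinstein structure}

Following Giroux \cite{Gi}, define a function $\phi$ and a real one-form $\theta$ on $C\setminus D$ by
\[
\phi=-\log|s|,\qquad \nabla s/s=-d\phi-i\theta .
\]
Then $d\theta=k\omega$. Taking the $(0,1)$ part of the second equation gives
\[
\mu:=d^c\phi-\theta=2\operatorname{Im}(\dbar s/s).
\]
Giroux makes $\partial s$ uniformly transverse and then modifies $s$ near its zeros. Our $s$ has no uniform bounds on its derivatives, so we modify the Liouville form instead. Put
\[
\theta'=\theta+\chi\mu .
\]

\begin{lem}\label{gradient}
For large $k$, the form $d(\theta+t\chi\mu)$ tames $J$ for all $t\in[0,1]$, and the Liouville field $Z$ of $\theta'$ satisfies
\[
d\phi(Z)\geq\tfrac14(|Z|^2+|d\phi|^2).
\]
The critical points of $\phi$ form a compact subset of the interior $\mathcal O$ of $\{\chi=1\}$.
\end{lem}

\begin{proof}
On the support of $\chi$, estimate (\ref{dbar}) and Lemma \ref{cutoff}(ii) give $|\mu|=O(k^{-1/2})$ and
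\[
|d\mu|=O\!\left(\frac{|\nabla\dbar s|}{|s|}+\frac{|\nabla s|\,|\dbar s|}{|s|^2}\right)=O(k^{-1/5}).
\]
With Lemma \ref{cutoff}(i) we obtain $|d(\chi\mu)|=O(1/\log k)$. This proves the first claim. It also shows that $d\theta'(v,Jv)=(1+o(1))|v|^2$ for every vector $v$, and that $|Z|=(1+o(1))|\theta'|$.

On the closure of $\{\chi<1\}$, estimate (\ref{dbar}) and Lemma \ref{cutoff}(iii) give $|\dbar s|=O(k^{-1/2})|\nabla s|$. Away from $D$ we divide by $|s|$ and find $|\mu|=O(k^{-1/2})(|d\phi|+|\theta|)$. Since $|\theta|\le|d\phi|+|\mu|$, it follows that
\begin{equation}\label{relative}
|\mu|=O(k^{-1/2})\,|d\phi|\qquad\text{on }\overline{\{\chi<1\}}\setminus D .
\end{equation}
Therefore $d^c\phi-\theta'=(1-\chi)\mu$ has norm $O(k^{-1/2})|d\phi|$ on all of $C\setminus D$. In particular $|Z|=(1+o(1))|d\phi|$, and
\[
d\phi(Z)=d^c\phi(JZ)=d\theta'(Z,JZ)+(1-\chi)\mu(JZ)=(1+o(1))|d\phi|^2 .
\]
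This gives the inequality.

At a critical point outside $\mathcal O$, estimate (\ref{relative}) would force $\mu=0$. Then $\theta=0$ and $\nabla s=0$, contradicting Lemma \ref{cutoff}(iii). The critical set is compact because $\{\chi=1\}$ is a compact subset of $C\setminus D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{divisor}]
Fix a large $k$. Choose a $C^2$-small function $f$, compactly supported in $\mathcal O$, such that $\phi+f$ is Morse, and replace $(\phi,\theta')$ by $(\phi+f,\theta'+d^cf)$. On $\mathcal O$ we still have $\theta'=d^c\phi$, and $d\theta'$ is still close to $k\omega$. So the taming property and the inequality of Lemma \ref{gradient} persist.

On $\{r\le1-\frac32\epsilon\}$ we have $s=e^{-k(r-1)}$, so $\phi=k(r-1)$ and $\theta'=k\lambda$. Elsewhere $|s|\le e^{3k\epsilon/2}+A$, which is much smaller than $e^{2k\epsilon}$. Hence $\partial C$ is the set where $\phi$ is minimal. For small $\delta>0$, the set $N=\{|s|\le\delta\}$ is a tubular neighborhood of $D$ disjoint from the support of $\chi$. Its boundary is a regular level set, on which the restriction of $\phi$ to $V=C\setminus\inte N$ is maximal. Thus $(V,\theta',\phi)$ is a Weinstein cobordism.

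It remains to identify the contact structure on $\partial N$. Choose a tubular projection $\pi$ onto $D$ and a unitary isomorphism $L^k\cong\pi^*(L^k|_D)$ which is the identity over $D$. Then $s$ defines an orientation-preserving diffeomorphism from a neighborhood of $D$ to a neighborhood of the zero section of $L^k|_D$, taking $N$ to the disc bundle of radius $\delta$. In these coordinates
\[
\theta=\theta_0+\nu .
\]
Here $-i\theta_0$ is the connection form of the unit circle bundle, extended invariantly under dilations, and $\nu$ is a smooth one-form whose pullback to $D$ is zero. The pullback of $\theta$ to the unit circle bundle under $v\mapsto\delta v$ therefore converges smoothly to the Boothby--Wang form $\theta_0$ as $\delta\to0$. Gray's theorem finishes the proof.
\end{proof}

\subsection{Dimension four}

For $n>0$, let $N_{g,n}$ be the disc bundle of Euler number $n$ over a closed oriented surface $D$ of genus $g$. Put $P_{g,n}=-\partial N_{g,n}$. The Boothby--Wang structure $\xi_{g,n}$ on $P_{g,n}$ is defined by any invariant one-form which restricts to minus the angular form on the fibers and whose differential is pulled back from a positive area form on $D$. These forms make up a convex set, so $\xi_{g,n}$ is well defined up to isotopy.

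Let $\kk$ be the spin-c structure on $N_{g,n}$ with $\langle c_1(\kk),D\rangle=2-2g+n$. By the adjunction formula it is the canonical one for any symplectic form making $D$ symplectic, and it restricts to $\s_{\xi_{g,n}}$.

\begin{defn}
Let $(C,\omega)$ be a cap of a contact 3-manifold $(Y,\xi)$. A \textbf{good divisor} is a surface $D\subset\inte C$ with a tubular neighborhood $N\cong N_{g,n}$ such that $n\geq g\geq2$, $\s_\omega|_N=\kk$, and $V=C\setminus\inte N$ is a Weinstein cobordism $(Y,\xi)\to(P_{g,n},\xi_{g,n})$ with canonical spin-c structure $\s_\omega|_V$.
\end{defn}

\begin{lem}\label{good}
Let $a\in H^2(C,\partial C;\mathbb Q)$ be sufficiently close to $[\omega,\lambda]$. Then $a=[\omega',\lambda]$ for a symplectic form $\omega'$ which equals $\omega$ near $\partial C$ and has $\s_{\omega'}=\s_\omega$. There is an $\omega'$-symplectic good divisor $D$ which is rationally dual to a positive multiple of $a$, and $\pi_1(D)\to\pi_1(C)$ is onto.
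\end{lem}

\begin{proof}
We obtain $\omega'$ by adding a small closed form supported in the interior. Rescale $\omega'$ and apply Theorem \ref{divisor}. This gives surfaces $D$ dual to $ma$ for arbitrarily large $m$.

The function $\phi$ has critical points of index at most two, so the connected manifold $V$ is built from a collar of $\partial N$ by attaching handles of index at least two. Hence $D$ is nonempty and connected, and $\pi_1(\partial N)\to\pi_1(V)$ is onto. So is $\pi_1(V)\to\pi_1(C)$, by general position.

The number $n=m^2a^2$ is a positive multiple of the symplectic area of $D$, so $a^2>0$. Since $2g-2=m^2a^2-m\,c_1(\s_\omega)\cdot a$, we have $n\geq g\geq2$ for large $m$.
\end{proof}

\section{Disc Bundles and Their Boundaries}

Throughout this section $N=N_{g,n}$ with $n\geq g\geq2$. The first lemma is the usual blow-up proof of the adjunction inequality.

\begin{lem}\label{adjunction}
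If $\langle c_1(\s),D\rangle<2-2g+n$, then $\psi(N,\s)=0$.
\end{lem}

\begin{proof}
The manifold $\tilde N=N\#n\CPbar$ contains a surface $\Sigma$ of genus $g$ and square zero in the class $[D]-\sum E_i$. Extend $\s$ to $\tilde\s$ with $\langle c_1(\tilde\s),E_i\rangle=1$. Then $\ell=\langle c_1(\tilde\s),\Sigma\rangle<2-2g$.

Cut $\tilde N$ along the boundary $S^1\times\Sigma$ of a neighborhood of $\Sigma$. The image of the Mayer--Vietoris map $H^1(S^1\times\Sigma)\to H^2(\tilde N)$ is generated by $PD[\Sigma]$, so (F1) and (F3) give
\[
\sum_{i\in\Z}\psi(\tilde N,\tilde\s+i\,PD[\Sigma])=0 .
\]
The $i$-th spin-c structure has $c_1^2=c_1(\tilde\s)^2+4i\ell$. The terms thus lie in distinct degrees, and each vanishes. By (F3), the term with $i=0$ is $\pm\psi(N,\s)$.
\end{proof}

The next lemma is a special case of a computation made over $\F$ in \cite[\S5.2]{OSint}. We include the argument to show that this case also holds over $\Z$.

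\begin{lem}\label{cyclic}
The $R$-module $H_{red}(\partial N,\kk)$ is cyclic. It is zero if $n>2g-2$.
\end{lem}

\begin{proof}
For large $d$ the module is a quotient of $H^+/U^dH^+$, so by (F5) it suffices to study $HF^+$. The manifold $\partial N$ is $n$-surgery on the Borromean knot in $\#^{2g}S^1\times S^2$. The knot complex is $\bigwedge^*R^{2g}\otimes R[U,U^{-1}]$ with zero differential \cite[\S9]{OSknot}. The summand $\bigwedge^p\otimes U^{-i}$ has filtration level $(i,l)=(i,i+p-g)$.

Let $A_m$ be the quotient complex $\{i\geq0\text{ or }l\geq m\}$, and let each $B_m$ be a copy of $\{i\geq0\}$. By the integer surgery formula \cite[Theorems 1.1 and 4.10]{OSint} and conjugation symmetry, $HF^+(\partial N,\kk)$ is the homology of the mapping cone of
\[
\bigoplus_{m\equiv g-1\ (\mathrm{mod}\ n)}A_m\ \xrightarrow{\ v+h\ }\bigoplus_{m\equiv g-1\ (\mathrm{mod}\ n)}B_m .
\]
Here $v_m:A_m\to B_m$ is the projection, and $h_m:A_m\to B_{m+n}$ is the projection onto $\{l\geq m\}$ followed by an isomorphism. Thus $v_m$ is an isomorphism for $m\geq g$, the map $h_m$ is an isomorphism for $m\le-g$, and $v_{g-1}$ is onto with kernel $R$.

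Since $g-1-2n\le-g$, cancelling these isomorphisms leaves
\[
HF^+(\partial N,\kk)\cong\ker\big(h_{g-1-n}+v_{g-1}:A_{g-1-n}\oplus A_{g-1}\to B_{g-1}\big).
\]
This kernel projects onto $A_{g-1-n}$ with kernel $R$. As $U$ is surjective on every $A_m$, the quotient $HF^+/U^dHF^+$ is cyclic. If $n>2g-2$, then $h_{g-1-n}$ is an isomorphism. In that case $HF^+\cong A_{g-1}$ and the quotient is zero.
\end{proof}

For every $g\geq2$ there is a K3 surface $S_0$ containing a smooth ample curve $D_0$ of genus $g$, necessarily of square $2g-2$ \cite[Chapter VIII]{Be}.

\begin{lem}\label{K3}
If $n\le2g-2$, there is a projective surface $S$ with $b^+(S)=3$ containing a smooth ample curve $D$ of genus $g$ and square $n$. The complement $X$ of a tubular neighborhood of $D$ is a Stein filling of $(P_{g,n},\xi_{g,n})$ with $b^+(X)=2$.
\end{lem}

\begin{proof}
The group $\operatorname{Pic}(S_0)$ is countable and $D_0$ has positive genus. We can therefore choose $2g-2-n$ distinct points $p_i\in D_0$ so that no nonzero divisor $\sum m_ip_i$ represents the restriction of a line bundle on $S_0$. Let $S$ be the blow-up at these points and $D$ the proper transform of $D_0$.

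Then $D^2=n>0$ and $D$ meets each exceptional curve. Any other irreducible curve different from $D$ projects to a curve which meets $D_0$. By our choice of points, some intersection occurs away from the $p_i$, so the original curve meets $D$. Hence $D$ is ample by the Nakai--Moishezon criterion.

Give $\mathcal O(D)$ a metric of positive curvature and let $s$ be a section defining $D$. Then $-\log|s|$ is strictly plurisubharmonic on $S\setminus D$. The last paragraph of the proof of Theorem \ref{divisor} identifies the contact structure on its high level sets.
\end{proof}

\begin{prop}\label{disc}
We have $\psi(N,\kk)=\pm j\,c(\xi_{g,n})$. If $n\le2g-2$, this class generates $H_{red}(\partial N,\kk)\cong R$.
\end{prop}

\begin{proof}
Both classes lie in $G=H_{red}(\partial N,\kk)$, the first by (F2). By Lemma \ref{cyclic} we may assume $n\le2g-2$. Remove a standard ball from the filling $X$ of Lemma \ref{K3} to obtain a Weinstein cobordism $X_0:(S^3,\xi_{std})\to(P_{g,n},\xi_{g,n})$. By (F2), each map $\varepsilon\circ F_{X_0^\dagger,\s}$ descends through $j$ to a homomorphism $f_\s:G\to R$.

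By (F6), the sum of the $f_\s$ takes $j\,c(\xi_{g,n})$ to $\pm1$. By (F4) for the K\"ahler surface $S$, the homomorphism $f_{\s_\omega}$ takes $\psi(N,\kk)$ to $\pm1$. If a homomorphism from a cyclic $R$-module to $R$ takes an element to $\pm1$, then the module is free and the element generates it. So both classes generate $G\cong R$, and they agree up to sign.
\end{proof}

\section{The Relative Invariant of a Cap}

For a cap $(C,\omega)$ with $b^+(C)\geq3$ and $e\in H^2(C;\Z)$, abbreviate $\Phi(C,\s_\omega+e)$ to $\Phi_C(e)$.

\begin{thm}\label{cap}
Let $(C,\omega)$ be a cap of $(Y,\xi)$ with $b^+(C)\geq3$. Then $\Phi_C(0)=\pm c(\xi)$, and $\Phi_C(e)=0$ for every $e\neq0$ with $\deg(e)\le0$.
\end{thm}

We first record two facts about caps. The existence of simply connected caps is known \cite{EMM}, but it is quick to deduce what we need from Lemma \ref{good}.

\begin{lem}\label{simply}
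Every contact 3-manifold has a simply connected cap with $b^+\geq3$.
\end{lem}

\begin{proof}
Start with any cap \cite{EH,Ga}, and perturb its form so that it has a symplectic divisor as in Lemma \ref{good}. Blowing up $n$ points of the divisor gives a cap $\tilde C$ containing a symplectic surface $\Sigma$ of genus $g$ and square zero, with $\pi_1(\Sigma)\to\pi_1(\tilde C)$ onto. Blowing up $2g-2$ points of $D_0\subset S_0$ gives a surface $\Sigma'\subset\tilde S$ of the same genus and square. The complement of $\Sigma'$ has $b^+\geq2$. It is simply connected, because an exceptional sphere meets $\Sigma'$ once.

Form the symplectic sum \cite{Go} of $\tilde C$ with two rescaled copies of $\tilde S$, along two parallel copies of $\Sigma$. The result is a cap with $b^+\geq4$. By van Kampen's theorem its fundamental group is the quotient of $\pi_1(\tilde C)$ by the normal closure of the image of $\pi_1(\Sigma)$, which is trivial.
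\end{proof}

Let $(W,\omega):(Y,\xi)\to(Y',\xi')$ be a strong cobordism and $C'$ a cap of $(Y',\xi')$ with $b^+(C')\geq3$. After rescaling $C'$ and inserting a piece of the symplectization of $\xi'$, the union $C=W\cup C'$ is a cap of $(Y,\xi)$.

\begin{lem}\label{gluing}
For $e\in H^2(W;\Z)$ we have
\[
F_{W^\dagger,\s_\omega+e}\,\Phi_{C'}(0)=\pm\sum_f\Phi_C(f),
\]
where $f$ runs over the classes in $H^2(C;\Z)$ with $f|_W=e$ and $f|_{C'}=0$. Each of them has $\deg(f)=\deg(e)$.
\end{lem}

\begin{proof}
Compute both sides by (F4), using the same surface in $C'$, and apply (F1). The relative symplectic class of $C$ is the sum of those of $W$ and $C'$, extended by zero. Hence $\deg(f)=\deg(f|_W)+\deg(f|_{C'})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cap}]
Let $D$ be any good divisor and write $C=V\cup N$. By (F4), Lemma \ref{adjunction} and Proposition \ref{disc},
\begin{align}
\Phi_C(e)&=0&&\text{if }\langle e,D\rangle<0,\label{negative}\\
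\Phi_C(e)&=\pm F_{V^\dagger,\s_\omega+e}\,c(\xi_{g,n})&&\text{if }\langle e,D\rangle=0,\label{zero}
\end{align}
with a sign independent of $e$. The condition $\langle e,D\rangle=0$ means that $e|_N=0$. Since $H^1(N)\to H^1(\partial N)$ is onto, the Mayer--Vietoris sequence shows that restriction is a bijection
\begin{equation}\label{bijection}
\{e\in H^2(C;\Z):\langle e,D\rangle=0\}\longrightarrow\{e'\in H^2(V;\Z):e'|_{\partial N}=0\}.
\end{equation}

\medskip
\noindent\textbf{Step 1.} \emph{If $e$ is not torsion and $\deg(e)\le0$, then $\Phi_C(e)=0$.}

By Poincar\'e--Lefschetz duality, $e$ defines a nonzero linear functional on $H^2(C,\partial C;\R)$. It is non-positive at $[\omega,\lambda]$, so it is negative at rational classes arbitrarily close to $[\omega,\lambda]$. Lemma \ref{good} then gives a good divisor with $\langle e,D\rangle<0$, and (\ref{negative}) applies.

\medskip
\noindent\textbf{Step 2.} \emph{The sum of $\Phi_C(e)$ over all torsion classes $e$ is $\pm c(\xi)$.}

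Take $\omega'$ and $D$ from Lemma \ref{good}. Only spin-c structures on $V$ which restrict to $\s_{\xi_{g,n}}$ act nontrivially on $c(\xi_{g,n})$. So (\ref{zero}), (\ref{bijection}) and (F6) give
\[
\sum_{\langle e,D\rangle=0}\Phi_C(e)=\pm c(\xi).
\]
The classes in this sum are exactly those of degree zero for $\omega'$. By Step 1 for $(C,\omega')$, only the torsion classes contribute.

\medskip
\noindent\textbf{Step 3.} \emph{If $(W,\omega):(Y_0,\xi_0)\to(Y_1,\xi_1)$ is a Weinstein cobordism and $e\neq0$, then $F_{W^\dagger,\s_\omega+e}\,c(\xi_1)=0$.}

In Heegaard Floer homology this is part of \cite[Theorem 1.3]{HTN}. The following argument works in both theories. Choose a cap $C'$ of $(Y_1,\xi_1)$ as in Lemma \ref{simply}. The group $H^2(C';\Z)$ has no torsion, so $c(\xi_1)=\pm\Phi_{C'}(0)$ by Step 2.

Consider a class $f$ in the sum of Lemma \ref{gluing}. It is nonzero, and it has degree zero because $W$ is exact. Since $H^1(C')=0$, it lies in
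\[
\ker\big(H^2(W\cup C')\to H^2(C')\big)\cong H^2(W,Y_1)\cong H_2(W,Y_0).
\]
This group is free, because $W$ is built on $Y_0$ from handles of index at most two. So $f$ is not torsion, and its term vanishes by Step 1.

\medskip
\noindent\textbf{Step 4.} Let $e\in H^2(C;\Z)$ be a nonzero torsion class and $D$ a good divisor. Then $\langle e,D\rangle=0$, and $e|_V\neq0$ by (\ref{bijection}). Equation (\ref{zero}) and Step 3 give $\Phi_C(e)=0$. Together with Steps 1 and 2, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\HMto_\bullet$ and $HF^+$]
Choose a cap $C'$ of $(Y',\xi')$ with $b^+\geq3$ and put $C=W\cup C'$. Theorem \ref{cap} for $C'$ and Lemma \ref{gluing} give
\[
F_{W^\dagger,\s_\omega+e}\,c(\xi')=\pm\sum_{f|_W=e,\ f|_{C'}=0}\Phi_C(f).
\]
If $\deg(e)\le0$, every $f$ in the sum has $\deg(f)\le0$. By Theorem \ref{cap} for $C$, only $f=0$ can contribute. This term occurs exactly when $e=0$, and then it equals $\pm c(\xi)$.
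\end{proof}

\section{The Hat Invariant and Weak Cobordisms}

\subsection{Connected sum along an arc}

In this subsection we work in Heegaard Floer homology over $\F$. Consider the exact sequence
\[
\cdots\to\HFhat\xrightarrow{\ \iota\ }HF^+\xrightarrow{\ U\ }HF^+\xrightarrow{\ p\ }\HFhat\to\cdots .
\]
The map $\iota$ commutes with cobordism maps and takes $\hat c$ to $c^+$. Put $\beta=p\circ\iota$, so that $\beta^2=0$. If the differential of $CF^-$ is written as $\partial_0+U\partial_1+\cdots$, then $\beta$ is the map induced by $\partial_1$.

Taking the connected sum of Heegaard diagrams at their basepoints identifies $\HFhat(Y_1\#Y_2)$ with $\HFhat(Y_1)\otimes\HFhat(Y_2)$, and $\hat c(\xi_1\#\xi_2)$ with $\hat c(\xi_1)\otimes\hat c(\xi_2)$ \cite{He}. This identification is induced by reducing modulo $U$ an equivalence $CF^-(Y_1\#Y_2)\simeq CF^-(Y_1)\otimes_{\F[U]}CF^-(Y_2)$ \cite[\S6]{OSprop}. Consequently
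\begin{equation}\label{leibniz}
\beta(x\otimes z)=\beta x\otimes z+x\otimes\beta z .
\end{equation}
Put $(P,\zeta)=(P_{2,2},\xi_{2,2})$ and $z=\hat c(\zeta)$. The next lemma is in the spirit of the closures used to define sutured monopole invariants (see \cite{BS}).

\begin{lem}\label{injective}
For every $Y$, the map $\HFhat(-Y)\to HF^+(-(Y\#P))$ given by $x\mapsto\iota(x\otimes z)$ is injective.
\end{lem}

\begin{proof}
By Proposition \ref{disc}, $j\,c^+(\zeta)$ generates $H_{red}(-P,\s_\zeta)\cong\F$, on which $U$ acts by zero. So $c^+(\zeta)$ is not in the image of $U$, which means that $\beta z\neq0$. As $\beta^2=0$, the classes $z$ and $\beta z$ are linearly independent. If $\iota(x\otimes z)=0$, then the right side of (\ref{leibniz}) vanishes, and this forces $x=0$.
\end{proof}

Let $(W,\omega)$ be a strong cobordism and $\gamma$ an embedded arc from $Y$ to $Y'$. Let $W_P$ be the manifold obtained by summing $W$ with $[0,1]\times P$ along $\gamma$ and a product arc. Let $q:W_P\to W$ be the degree one map which collapses the punctured copies of $P$.

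\begin{lem}\label{sum}
For a suitable framing of $\gamma$, the manifold $W_P$ carries a form $\omega_P$ making it a strong symplectic cobordism $(Y\#P,\xi\#\zeta)\to(Y'\#P,\xi'\#\zeta)$. For every $e\in H^2(W;\Z)$ we have $(\s_\omega+e)\#\s_\zeta=\s_{\omega_P}+q^*e$ and $\deg(q^*e)=\deg(e)$.
\end{lem}

\begin{proof}
Isotope and parametrize $\gamma$ so that it follows the Liouville flow near its ends. Since $H^2(\partial W\cup\gamma,\partial W;\R)=0$, the form $\lambda$ extends to a primitive $\lambda_0$ of $\omega$ near $\partial W\cup\gamma$. Choose a function $f$ near $\gamma$, locally constant near the two ends, with $df=\omega(\dot\gamma,\cdot)-\lambda_0$ at the points of $\gamma$. Then $\lambda_0+df$ still extends $\lambda$, and $\gamma$ is a trajectory of its Liouville field.

The trajectories starting in a small Darboux ball $B\subset Y$ about the initial point of $\gamma$ sweep out a region
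\[
\{(r,y):y\in B,\ 1\le r\le h(y)\},\qquad h>1,
\]
on which the primitive is $r\alpha$. The graph of $h$ lies in $Y'$. Form the contact connected sum with $(P,\zeta)$ inside $B$. On $B\#P$ choose a contact form $\alpha^\#$ and a function $h^\#>1$ which agree with $\alpha$ and $h$ near $\partial B$. Replace the region above by
\[
\{(r,y):y\in B\#P,\ 1\le r\le h^\#(y)\}
\]
with the form $d(r\alpha^\#)$. This is the required cobordism.

The two spin-c structures in the statement agree on both sides of the neck $[0,1]\times S^2$, so they are equal. The relative symplectic classes of $W$ and $W_P$ are represented by one and the same form, supported away from the modified region. Hence the degrees agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\HFhat$]
Choose a handle decomposition of $W$ in which a neighborhood of $\gamma$ is a product missing all the handles. The same handles build $W_P$. We may compute its map by summing every Heegaard diagram for $W$ with a diagram for $P$ at the basepoint. The curves counted by the hat maps avoid the connected sum region, so
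\[
\hat F_{W_P^\dagger,\,\s\#\s_\zeta}(x\otimes z)=\hat F_{W^\dagger,\s}(x)\otimes z .
\]
Taking $x=\hat c(\xi')$ and applying $\iota$, we get
\[
\iota\big(\hat F_{W^\dagger,\s_\omega+e}\,\hat c(\xi')\otimes z\big)=F_{W_P^\dagger,\,\s_{\omega_P}+q^*e}\,c^+(\xi'\#\zeta).
\]
The map $q^*$ is injective because $q$ has degree one. We now use the case of $HF^+$, which has been proved. If $e=0$, the right side is $c^+(\xi\#\zeta)=\iota(\hat c(\xi)\otimes z)$. If $e\neq0$ and $\deg(e)\le0$, it is zero. Lemma \ref{injective} completes the proof.
\end{proof}

\subsection{Weakly convex boundaries}

We return to $H^+=\HMto_\bullet$ or $HF^+$, and write $\doteq$ for equality up to a unit of $\Lambda$. A closed two-form $\Omega$ on a cobordism $M$ determines twisted groups with coefficients in $\Lambda$ for its ends, and a total map $F_{M;\Omega}$ between them. In the monopole theory one uses a real relative cycle dual to $\Omega$. We need two more known results.

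\medskip
\noindent\textbf{(F7) Twisted maps} (\cite[\S\S3.7, 23.3]{KM}, \cite{KMOS}, \cite[\S3]{OSgenus}, \cite[Theorem 3.9]{OStri}). These maps compose, up to a unit. If $[\Omega]$ lifts to $a\in H^2(M,\partial M;\R)$, then the twisted groups of the ends are $H^+\otimes\Lambda$, the twisted contact classes are $c\otimes1$ up to a unit, and for any spin-c structure $\s$
\[
F_{M;\Omega}\doteq\sum_{e\in H^2(M;\Z)}t^{\langle e\smile a,[M,\partial M]\rangle}F_{M,\s+e}.
\]
This formula fixes our normalization of the twisting.

\medskip
\noindent\textbf{(F8) Legendrian surgery} (\cite[Theorem 2.22 and Remark 2.24]{BS}, \cite[\S3]{GV}). If $V:(Y',\xi')\to(Y'',\xi'')$ is the trace of a Legendrian surgery and $\Omega$ is any closed two-form on $V$, then $F_{V^\dagger;\Omega}\,c(\xi'';\Omega)\doteq c(\xi';\Omega)$.

\begin{proof}[Proof of Theorem \ref{weak}]
We use Etnyre's construction \cite{Et}. It is stated for weak fillings, but it only involves a neighborhood of the convex boundary. There is a Legendrian link in $(Y',\xi')$ on which Legendrian surgery gives a homology sphere $(Y'',\xi'')$. Let $V$ be the trace. The form $\omega$ extends to a symplectic form $\Omega$ on $M=W\cup V$ for which $Y''$ is weakly convex. Since $H^2(Y'';\R)=0$, we can modify $\Omega$ in a collar of $Y''$ so that $(M,\Omega)$ is a strong cobordism from $(Y,\xi)$ to $(Y'',\xi'')$ \cite[Proposition 4.1]{El}. By (F8) and (F7),
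\[
F_{W^\dagger;\omega}\,c(\xi';\omega)\doteq F_{W^\dagger;\Omega}\,F_{V^\dagger;\Omega}\,c(\xi'')\doteq\sum_{e\in H^2(M;\Z)}t^{\deg(e)}\,F_{M^\dagger,\s_\Omega+e}\,c(\xi'').
\]
The sum is finite by (F1). By Theorem \ref{main}, the term with $e=0$ is $\pm c(\xi)$, and every other nonzero term has $\deg(e)>0$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AGM} D. Auroux, D. Gayet and J.-P. Mohsen, \emph{Symplectic hypersurfaces in the complement of an isotropic submanifold}, Math. Ann. 321 (2001).
\bibitem{BS} J. Baldwin and S. Sivek, \emph{A contact invariant in sutured monopole homology}, Forum Math. Sigma 4 (2016).
\bibitem{Be} A. Beauville, \emph{Complex algebraic surfaces}, 2nd ed., Cambridge Univ. Press, 1996.
\bibitem{CM} A. Cavallo and I. Matkovi\v{c}, \emph{The hat and plus version of the Heegaard Floer contact invariant are not equivalent}, arXiv:2604.28170.
\bibitem{CW} J. Chaidez and B. Wormleighton, \emph{ECH embedding obstructions for rational surfaces}, arXiv:2008.10125.
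\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.
\bibitem{CGH} V. Colin, P. Ghiggini and K. Honda, \emph{The equivalence of Heegaard Floer homology and embedded contact homology III: from hat to plus}, Publ. Math. IH\'ES 139 (2024).
\bibitem{Do} S. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).
\bibitem{Ec} M. Echeverria, \emph{Naturality of the contact invariant in monopole Floer homology under strong symplectic cobordisms}, Algebr. Geom. Topol. 20 (2020); arXiv:1808.06564.
\bibitem{El} Y. Eliashberg, \emph{A few remarks about symplectic filling}, Geom. Topol. 8 (2004).
\bibitem{Et} J. Etnyre, \emph{On symplectic fillings}, Algebr. Geom. Topol. 4 (2004).
\bibitem{EH} J. Etnyre and K. Honda, \emph{On symplectic cobordisms}, Math. Ann. 323 (2002).
\bibitem{EMM} J. Etnyre, H. Min and A. Mukherjee, \emph{On 3-manifolds that are boundaries of exotic 4-manifolds}, Trans. Amer. Math. Soc. 375 (2022).
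\bibitem{Ga} D. Gay, \emph{Explicit concave fillings of contact three-manifolds}, Math. Proc. Cambridge Philos. Soc. 133 (2002).
\bibitem{Gh} P. Ghiggini, \emph{Ozsv\'ath--Szab\'o invariants and fillability of contact structures}, Math. Z. 253 (2006).
\bibitem{GV} P. Ghiggini and J. Van Horn-Morris, \emph{Tight contact structures on the Brieskorn spheres $-\Sigma(2,3,6n-1)$ and contact invariants}, J. Reine Angew. Math. 718 (2016).
\bibitem{Gi} E. Giroux, \emph{Remarks on Donaldson's symplectic submanifolds}, Pure Appl. Math. Q. 13 (2017).
\bibitem{Go} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).
\bibitem{He} M. Hedden, \emph{An Ozsv\'ath--Szab\'o Floer homology invariant of knots in a contact manifold}, Adv. Math. 219 (2008).
\bibitem{HTN} M. Hedden and L. Tovstopyat-Nelip, \emph{On naturality of the Ozsv\'ath--Szab\'o contact invariant}, Open Book Ser. 5 (2022); arXiv:2103.06396.
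\bibitem{HT} M. Hutchings and C. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions II}, Geom. Topol. 17 (2013).
\bibitem{Ii} N. Iida, \emph{The three-dimensional symplectization question for small Seifert L-spaces and further classes}, arXiv:2609.29534.
\bibitem{KM97} P. Kronheimer and T. Mrowka, \emph{Monopoles and contact structures}, Invent. Math. 130 (1997).
\bibitem{KM} P. Kronheimer and T. Mrowka, \emph{Monopoles and three-manifolds}, Cambridge Univ. Press, 2007.
\bibitem{KMOS} P. Kronheimer, T. Mrowka, P. Ozsv\'ath and Z. Szab\'o, \emph{Monopoles and lens space surgeries}, Ann. of Math. 165 (2007).
\bibitem{KLT} \c{C}. Kutluhan, Y.-J. Lee and C. Taubes, \emph{HF\,=\,HM, I--V}, Geom. Topol. 24 (2020).
\bibitem{LM} T.-J. Li and C. Y. Mak, \emph{The Kodaira dimension of contact 3-manifolds and geography of symplectic fillings}, arXiv:1610.06870.
\bibitem{LMY} T.-J. Li, C. Y. Mak and K. Yasui, \emph{Calabi--Yau caps, uniruled caps and symplectic fillings}, Proc. Lond. Math. Soc. 114 (2017).
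\bibitem{Lin} F. Lin, \emph{Indefinite Stein fillings and Pin(2)-monopole Floer homology}, arXiv:1907.07566.
\bibitem{MT} T. Mark and B. Tosun, \emph{On Weinstein domains in symplectic manifolds}, arXiv:2512.04278.
\bibitem{Mo} J.-P. Mohsen, \emph{Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces}, Ann. Fac. Sci. Toulouse Math. 28 (2019). Section numbers refer to arXiv:1307.0837.
\bibitem{MR} T. Mrowka and Y. Rollin, \emph{Legendrian knots and monopoles}, Algebr. Geom. Topol. 6 (2006).
\bibitem{OSS} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, \emph{Planar open books and Floer homology}, Int. Math. Res. Not. (2005).
\bibitem{OSprop} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004).
\bibitem{OSknot} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).
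\bibitem{OSsymp} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic triangle invariants and the topology of symplectic four-manifolds}, Duke Math. J. 121 (2004).
\bibitem{OSgenus} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. 8 (2004).
\bibitem{OScontact} P. Ozsv\'ath and Z. Szab\'o, \emph{Heegaard Floer homology and contact structures}, Duke Math. J. 129 (2005).
\bibitem{OStri} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. 202 (2006).
\bibitem{OSint} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and integer surgeries}, Algebr. Geom. Topol. 8 (2008).
\bibitem{Pl} O. Plamenevskaya, \emph{Contact structures with distinct Heegaard Floer invariants}, Math. Res. Lett. 11 (2004).
\bibitem{Si} S. Sivek, \emph{Monopole Floer homology and Legendrian knots}, Geom. Topol. 16 (2012).
\bibitem{Ta1} C. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).
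\bibitem{Ta2} C. Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995).
\bibitem{Ta3} C. Taubes, \emph{Embedded contact homology and Seiberg--Witten Floer cohomology I--V}, Geom. Topol. 14 (2010).
\bibitem{Ze} I. Zemke, \emph{Graph cobordisms and Heegaard Floer homology}, arXiv:1512.01184.
\end{thebibliography}

\end{document}
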